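\documentclass[10pt, conference, onecolumn]{IEEEtran}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{cite}

\newtheorem{rem}{Remark}
\newtheorem{theo}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}

\newcommand{\rank}{\operatorname{rank}}
\newcommand{\F}{\mathbb{F}}

\newenvironment{example}[1][Example]{\begin{trivlist}
\item[\hskip \labelsep {\bfseries #1}]}{\end{trivlist}}

\begin{document}
\title{Secret Sharing with Information Ratio $O(1.273^n)$\\ through Hadamard Designs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A secret sharing scheme stores a file among $n$ parties so that prescribed sets of parties can decode it and all other sets learn nothing.
Its storage cost is the {\it information ratio}, the size of the largest share divided by the size of the file.
How small this ratio can be made for general access structures is a long-standing open problem.
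The best known upper bound is $2^{0.496n+o(n)}$, and scalar linear schemes cannot go below $2^{n/2-o(n)}$.
In this work, we show that every access structure has a perfect multilinear scheme with information ratio $\varphi^{n/2+o(n)}<2^{0.3472n+o(n)}$, where $\varphi$ is the golden ratio.
Files of $2^{O(n)}$ bits suffice for ratio $O(1.273^n)$, and exponentially long files are necessary for binary multilinear schemes with this ratio.
Our construction uses the perfect interference alignment of the Hadamard storage codes of Papailiopoulos, Dimakis, and Cadambe \cite{PDC}.
The repair equations of these codes read one entry of the truth table of the access structure, at a cost that depends only on how many entries one coalition can ask for.
\end{abstract}

\section{Introduction}
A file that is spread over many servers often has to be protected against disclosure as well as against loss.
Secret sharing \cite{Shamir,Blakley} gives both guarantees without computational assumptions.
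A dealer encodes the file, called the secret, into one share for each of $n$ parties.
Authorized sets of parties recover the secret, and the shares of any other set are independent of it.
The family of authorized sets is the {\it access structure}.

A central problem in this area is to find how much storage an arbitrary access structure requires.
Two metrics are in use.
One is the share size for a one-bit secret.
The other is the {\it information ratio}, the number of bits in the largest share per bit of the secret, where the secret may be long.
A bound on the first metric is also a bound on the second.
The known lower bounds on the information ratio are $\Omega(n/\log n)$, by Csirmaz \cite{Csirmaz}, and recently $\Omega(n)$, by Williamson \cite{Williamson}.
For multilinear schemes, which are the vector linear codes of this setting, a superpolynomial lower bound was given in \cite{BBPT}.

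The upper bounds are exponential.
The bound $2^{n-o(n)}$ of Ito {\it et al.} \cite{ISN} stood for three decades, until Liu and Vaikuntanathan \cite{LV} lowered the exponent to $0.994$.
It was then reduced to $0.892$ \cite{ABFNP}, $0.637$ \cite{ABNP}, and $0.585$ \cite{AN}.
In 2026, Nir \cite{Nir} gave a linear scheme with shares of $2^{\lceil n/2\rceil-1}+1$ bits, which matches the counting lower bound $2^{n/2-o(n)}$ for scalar linear schemes \cite{BGW,Nir}.
By combining a variant of it with a nonlinear scheme of \cite{ABNP}, he obtained the current record of $2^{0.496n+o(n)}$.

All of these upper bounds hold for one-bit secrets.
Long secrets are known to help for {\it uniform} access structures, in which only the sets of one particular size are classified arbitrarily \cite{AA,ABFNP}.
For general access structures, to our knowledge, long secrets have not led to an exponent smaller than the one known for a single bit.

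{\bf Our Contribution}:
We lower the exponent of the information ratio of general access structures from $0.496$ to
\begin{equation}
\tfrac12\log_2\varphi=0.3471\ldots,\qquad \varphi=\tfrac{1+\sqrt5}{2}.\nonumber
\end{equation}
Our schemes are perfectly correct, perfectly private, and linear over $\F_2$.
Hence, in the worst case over access structures, vector linear schemes are exponentially more efficient than scalar linear ones.
We do not determine the optimal exponent, and we do not improve the known bounds for one-bit secrets.

Our main tool comes from the repair of erasure codes.
Papailiopoulos {\it et al.} \cite{PDC} made the asymptotic interference alignment of \cite{CJ} exact by representing vectors as dots on a lattice that wraps around.
In their $m$-parity code each node has a key matrix, and the repair subspace of a node is invariant under every key matrix except its own.
We let the nodes be the possible {\it coalitions} within a small block of parties.
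Repairing the node of coalition $A$ then extracts the truth table entry at $A$, while the interference from all other entries stays inside a $1/m$ fraction of the dots.
An unauthorized set can avoid these dots for all of its subsets of a given size at once, provided that $m$ is at least twice their number.

The resulting cost is one-sided, and a transposed design has its cost on the opposite side.
We use one design on some blocks and the transposed one on the rest.
The two costs are then added rather than multiplied, and balancing them gives the golden ratio.

{\it Scheme Parameters:}
For secrets of $2^{O(n)}$ bits, the information ratio is $O(1.273^n)$.
For secrets of $2^{O(n^2)}$ bits, it is $\varphi^{n/2}\,2^{O(n\log\log n/\log n)}$.
Longer secrets can be handled block by block.

\section{Multilinear Schemes with $n$ Parties}
In this section, we set up the model and express the share size as a rank.
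An access structure on the parties $[n]=\{1,\ldots,n\}$ is a monotone function $f:2^{[n]}\to\{0,1\}$ with $f(\emptyset)=0$ and $f([n])=1$.
A set $Z$ is authorized when $f(Z)=1$.
We write $\mathcal A$ for the family of minimal authorized sets and $\mathcal B$ for the family of maximal unauthorized sets.
Logarithms are to base $2$.

A multilinear scheme over $\F_q$ encodes a secret ${\bf s}\in\F_q^\ell$ into shares ${\bf y}_i\in\F_q^{d_i}$, $i\in[n]$, which are linear functions of ${\bf s}$ and of a uniformly random vector.
The shares of each $A\in\mathcal A$ must determine ${\bf s}$.
The joint distribution of the shares of each $B\in\mathcal B$ must not depend on ${\bf s}$.
The information ratio is $\rho=\max_i d_i/\ell$.

An {\it array} ${\bf M}$ assigns an $\ell\times\ell$ matrix ${\bf M}(A,B)$ to every pair $(A,B)\in\mathcal A\times\mathcal B$.
Its rank is the rank of the block matrix with these blocks.
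Equivalently, $\rank({\bf M})\le d$ exactly when
\begin{equation}
{\bf M}(A,B)={\bf L}_A{\bf R}_B,\qquad {\bf L}_A\in\F_q^{\ell\times d},\quad {\bf R}_B\in\F_q^{d\times \ell},
\end{equation}
where ${\bf L}_A$ depends only on $A$ and ${\bf R}_B$ only on $B$.
An array that is defined on a subset $\mathcal A'\times\mathcal B'$ is extended by zeros, which does not change its rank.
We say that ${\bf M}$ {\it belongs to party $i$} if ${\bf M}(A,B)={\bf 0}$ whenever $i\notin A\setminus B$.

The following lemma is the vector form of the standard description of monotone span programs \cite{KW,Gal}, which is related to the rank method of \cite{Razborov}.

\begin{lem}\label{lem:scheme}
Let ${\bf M}_1,\ldots,{\bf M}_n$ be arrays such that ${\bf M}_i$ belongs to party $i$ and
\begin{equation}
\sum_{i=1}^n{\bf M}_i(A,B)={\bf I}_\ell\quad\text{for all }(A,B)\in\mathcal A\times\mathcal B.\label{eq:decomp}
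\end{equation}
Then $f$ has a multilinear scheme with secrets in $\F_q^\ell$ and $d_i=\rank({\bf M}_i)$.
\end{lem}
A proof is included in the Appendix.

Our task is thus to split the identity into $n$ arrays of low rank.
It is enough to assign each term to a small group of parties.

\begin{lem}\label{lem:charge}
Let $S\subseteq[n]$, and let ${\bf M}$ be an array that vanishes whenever $A\cap S\subseteq B\cap S$.
Then ${\bf M}=\sum_{i\in S}{\bf M}_i$, where ${\bf M}_i$ belongs to party $i$ and $\rank({\bf M}_i)\le 2^{|S|}\rank({\bf M})$.
\end{lem}
\begin{IEEEproof}
Let ${\bf M}_i(A,B)={\bf M}(A,B)$ if $i$ is the smallest element of $(A\setminus B)\cap S$, and let it be zero otherwise.
These arrays add up to ${\bf M}$, and ${\bf M}_i$ belongs to party $i$.
Group the block rows by the value of $A\cap S$.
Within one group, ${\bf M}_i$ is obtained from ${\bf M}$ by setting some block columns to zero, so it has rank at most $\rank({\bf M})$.
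There are at most $2^{|S|}$ groups.
\end{IEEEproof}

\section{A Scheme with Information Ratio $\varphi^{n/2+o(n)}$}
For $0\le a\le b\le n$, let
\begin{equation}
\tau=\log\binom{b}{a},\qquad \tau'=\log\binom{n-a}{n-b},\qquad h(a,b)=\frac{\tau\tau'}{\tau+\tau'},\label{eq:h}
\end{equation}
with $h(a,b)=0$ if $\tau=\tau'=0$.
The two binomial coefficients count the $a$-subsets of a $b$-set and the $b$-supersets of an $a$-set.
Let $h(f)$ be the maximum of $h(|A|,|B|)$ over all $A\in\mathcal A$ and $B\in\mathcal B$ with $|A|\le|B|$, or zero if there is no such pair.

Fix a block size $r\ge1$, and set
\begin{equation}
k=\lceil n/r\rceil,\qquad M=2^{r+1},\qquad N=2^r,\qquad w=M^N/2.\label{eq:params}
\end{equation}

\begin{theo}\label{thm:main}
Let $f$ be any access structure on $n$ parties, and let $q\ge 2w$ be a prime power.
Then $f$ has a multilinear scheme over $\F_q$ with secrets of $\ell=w^k$ symbols and information ratio
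\begin{equation}
\rho\le 2^{3r+1}\,(3r+3)^{2k}\,2^{h(f)}.\label{eq:main}
\end{equation}
Moreover, $2^{h(f)}\le\varphi^{n/2}$.
\end{theo}

\begin{cor}\label{cor:main}
There is a constant $C$ such that every access structure on $n$ parties has an $\F_2$-linear scheme with secrets of at most $2^{Cn}$ bits and $\rho\le C\cdot1.273^n$.
It also has an $\F_2$-linear scheme with secrets of $2^{O(n^2)}$ bits and $\rho\le\varphi^{n/2}\,2^{O(n\log\log n/\log n)}$.
\end{cor}
\begin{IEEEproof}
Take $q=2w$, which is a power of $2$.
The scheme of Theorem \ref{thm:main} is then $\F_2$-linear, and for $r\le n$ its secret has $w^k\log q=2^{O(2^rn)}$ bits.
Since $\sqrt\varphi<1.2721$, there is a constant $r$ with $(3r+3)^{2/r}\sqrt\varphi\le1.273$.
This gives the first claim, with small $n$ absorbed by the constant $C$.
For the second claim, take $r=\lceil\log n\rceil$.
\end{IEEEproof}

\begin{rem}
The bound is smaller when $f$ is nontrivial only near the middle layer.
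Let $n/3\le a\le n/2$ and $b=n-a$.
Suppose that all sets of size less than $a$ are unauthorized and all sets of size more than $b$ are authorized.
Then both binomial coefficients in (\ref{eq:h}) are at most $\binom ba$ for every pair that enters $h(f)$.
Hence $\rho\le\binom ba^{1/2}2^{o(n)}$.
This is the square root of the cost $\binom ba2^{o(n)}$ of the scheme of \cite{ABNP} for such structures.
\end{rem}

We outline the proof before giving it.
If $A\subseteq B$ held on every block of parties, we could pick a set $Z$ between $A$ and $B$, and monotonicity would give the contradiction $1=f(A)\le f(Z)\le f(B)=0$.
We build an array ${\bf H}$ that plays the role of $f(Z)$.
Each of the two inequalities then turns into a sum of arrays, one for each block, that vanish when the inclusion holds on that block.
In Section IV we construct the matrices for a single block.
We decompose ${\bf I}_\ell-{\bf H}$ in Section V and ${\bf H}$ in Section VI, and we bound the share size in Section VII.

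\section{Lattice Designs for a Block of Parties}
In this section, $S$ is a set of at most $r$ parties and $0\le a\le b\le|S|$.
The letters $A$, $B$, and $Z$ denote subsets of $S$, with $|A|=a$, $|B|=b$, and $Z$ arbitrary.

A {\it $(u,v)$-design} for $(S,a,b)$ consists of matrices
\begin{equation}
{\bf Q}_A\in\F_q^{w\times v},\qquad {\bf P}_Z\in\F_q^{v\times u},\qquad {\bf U}_B\in\F_q^{u\times w}
\end{equation}
with the following property.
Whenever $A\subseteq B$, there is a set $Z^*$ with $A\subseteq Z^*\subseteq B$ such that
\begin{equation}
{\bf Q}_A{\bf P}_Z{\bf U}_B=\left\{
\begin{array}{ll}
{\bf I}_w,& Z=Z^*,\\
{\bf 0},& Z\ne Z^*.
\end{array}\right.\label{eq:design}
\end{equation}
Nothing is required when $A\not\subseteq B$.
We would like the two {\it widths} $u$ and $v$ to be small multiples of $w$.
The relevant quantities will be
\begin{equation}
t=\binom ba\quad\text{and}\quad t'=\binom{|S|-a}{|S|-b},
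\end{equation}
both of which lie between $1$ and $2^r$.

Consider the lattice $\Lambda=\mathbb Z_M^N$, which has $2w$ dots, and let the dots ${\bf z}\in\Lambda$ index the standard basis of $\F_q^{2w}$.
Since $N=2^r$, each subset $Z\subseteq S$ can be given its own coordinate $z_Z$.
Let $m$ be the smallest power of $2$ with $m\ge2t$.
Then $m<4t$, and $m$ divides $M$.
For each $Z$ we define two $2w\times2w$ matrices:
\begin{itemize}
\item ${\bf X}_Z$ is the permutation matrix that adds $1$ to the coordinate $z_Z$ of every dot, modulo $M$.
\item ${\bf D}_Z$ is the diagonal projection that keeps the dots with $z_Z\equiv0\pmod m$ and erases the others.
\end{itemize}

\begin{lem}\label{lem:lattice}
We have ${\bf D}_A{\bf X}_Z={\bf X}_Z{\bf D}_A$ for $Z\ne A$, and
\begin{equation}
\sum_{c=0}^{m-1}{\bf X}_A^{-c}{\bf D}_A{\bf X}_A^{c}={\bf I}_{2w}.
\end{equation}
\end{lem}
\begin{IEEEproof}
For $Z\ne A$, the shift ${\bf X}_Z$ does not change $z_A$.
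The matrix ${\bf X}_A^{-c}{\bf D}_A{\bf X}_A^{c}$ is the projection on the dots with $z_A+c\equiv0\pmod m$.
Every dot satisfies this for exactly one $c\in\{0,\ldots,m-1\}$.
\end{IEEEproof}

\begin{rem}
Lemma \ref{lem:lattice} is the alignment property of \cite[Lemma 4]{PDC}.
There, the ${\bf X}$ matrices are diagonal with roots of unity as entries, and the dots label the columns of a Hadamard matrix.
In the basis of these columns they become lattice shifts, as in the permutation codes of \cite{TWB,CHL}.
We work in that basis because it needs no roots of unity.
The image of ${\bf D}_A$ is the repair subspace of node $A$.
\end{rem}

\begin{example}
Take two keys and the smaller lattice $\mathbb Z_2^2$ with $m=2$, and let ${\bf x}=(x_{00},x_{01},x_{10},x_{11})$.
The projection ${\bf D}_1$ keeps the first two entries.
From ${\bf x}$ and ${\bf X}_1{\bf x}$ it keeps $(x_{00},x_{01})$ and $(x_{10},x_{11})$, which is all of ${\bf x}$.
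From ${\bf x}$ and ${\bf X}_2{\bf x}$ it keeps $(x_{00},x_{01})$ and $(x_{01},x_{00})$.
Therefore, on vectors with $x_{00}=x_{01}=0$, the first key passes all the data and the second key passes nothing.
\end{example}

We now choose the data so that this happens for all $t$ subsets of $B$ simultaneously.

\begin{lem}\label{lem:design}
For every $(S,a,b)$ there exist
\begin{itemize}
\item a design of {\it type I}, with $u=2w$ and $v\le8tw$, and
\item a design of {\it type II}, with $u\le8t'w$ and $v=2w$.
\end{itemize}
\end{lem}
\begin{IEEEproof}
Since $q\ge2w$, there is a $w\times2w$ Vandermonde matrix ${\bf G}$ over $\F_q$ in which any $w$ columns are linearly independent.
We index its columns by the dots and set
\begin{equation}
{\bf P}_Z=\left[\begin{array}{c}{\bf I}_{2w}\\ {\bf X}_Z\\ \vdots\\ {\bf X}_Z^{m-1}\end{array}\right],\qquad
{\bf Q}_A={\bf G}\left[{\bf D}_A\;\;\;{\bf X}_A^{-1}{\bf D}_A\;\;\ldots\;\;{\bf X}_A^{-(m-1)}{\bf D}_A\right].
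\end{equation}
Thus $u=2w$ and $v=2mw\le8tw$.
By Lemma \ref{lem:lattice},
\begin{equation}
{\bf Q}_A{\bf P}_Z={\bf G}\sum_{c=0}^{m-1}{\bf X}_A^{-c}{\bf D}_A{\bf X}_Z^{c}=\left\{
\begin{array}{ll}
{\bf G},& Z=A,\\
{\bf G}\left(\sum_{c=0}^{m-1}{\bf X}_A^{-c}{\bf X}_Z^{c}\right){\bf D}_A,& Z\ne A.
\end{array}\right.\label{eq:align}
\end{equation}
All the interference from keys $Z\ne A$ is therefore aligned on the dots kept by ${\bf D}_A$.

Fix $B$.
Each of the $t$ projections ${\bf D}_A$ with $A\subseteq B$ keeps a $1/m$ fraction of the dots.
Since $t/m\le1/2$, we can choose $w$ dots that are kept by none of them.
The corresponding columns of ${\bf G}$ form an invertible matrix.
Let ${\bf U}_B$ have the inverse of this matrix in the rows of the chosen dots, and zeros in all other rows.
Then
\begin{equation}
{\bf G}{\bf U}_B={\bf I}_w\quad\text{and}\quad{\bf D}_A{\bf U}_B={\bf 0}\;\text{ for all }A\subseteq B.
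\end{equation}
Together with (\ref{eq:align}), this gives (\ref{eq:design}) with $Z^*=A$, and we have a design of type I.

For type II, write $\bar Z=S\setminus Z$.
Take a type I design $({\bf Q}',{\bf P}',{\bf U}')$ for $(S,|S|-b,|S|-a)$, whose widths are $2w$ and at most $8t'w$.
Set
\begin{equation}
{\bf Q}_A=({\bf U}'_{\bar A})^T,\qquad{\bf P}_Z=({\bf P}'_{\bar Z})^T,\qquad{\bf U}_B=({\bf Q}'_{\bar B})^T.
\end{equation}
If $A\subseteq B$, then $\bar B\subseteq\bar A$, and ${\bf Q}_A{\bf P}_Z{\bf U}_B=({\bf Q}'_{\bar B}{\bf P}'_{\bar Z}{\bf U}'_{\bar A})^T$ satisfies (\ref{eq:design}) with $Z^*=B$.
Transposition exchanges the two widths.
\end{IEEEproof}

\section{Alignment with the Authorized Sets}
We return to $n$ parties and partition them into blocks $S_1,\ldots,S_k$ of size at most $r$.
For $Z\subseteq[n]$ we write $Z_j=Z\cap S_j$, and we call $(|Z_1|,\ldots,|Z_k|)$ the {\it profile} of $Z$.

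In this section and the next, we fix profiles $(a_1,\ldots,a_k)$ and $(b_1,\ldots,b_k)$ with $a_j\le b_j$ for all $j$.
All arrays are restricted to the sets $A\in\mathcal A$ and $B\in\mathcal B$ that have these profiles.
We also fix a $(u_j,v_j)$-design $({\bf Q}^{(j)},{\bf P}^{(j)},{\bf U}^{(j)})$ for each $(S_j,a_j,b_j)$, and we let
\begin{equation}
{\bf W}_j(Y)={\bf Q}^{(j)}_{A_j}{\bf P}^{(j)}_Y{\bf U}^{(j)}_{B_j},\qquad Y\subseteq S_j.
\end{equation}
The dependence on $(A,B)$ is left implicit.
For functions ${\bf F}_j$ from the subsets of $S_j$ to $w\times w$ matrices, define the $\ell\times\ell$ matrix
\begin{equation}
\langle{\bf F}_1,\ldots,{\bf F}_k\rangle=\sum_{Z\subseteq[n]}f(Z)\,{\bf F}_1(Z_1)\otimes\cdots\otimes{\bf F}_k(Z_k).\label{eq:bracket}
\end{equation}
This expression is linear in each argument.
Our intermediate array is
\begin{equation}
{\bf H}(A,B)=\langle{\bf W}_1,\ldots,{\bf W}_k\rangle.
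\end{equation}

\begin{lem}\label{lem:up}
We have ${\bf I}_\ell-{\bf H}=\sum_{j=1}^k{\bf E}_j$, where the array ${\bf E}_j$ vanishes whenever $A_j\subseteq B_j$, and
\begin{equation}
\rank({\bf E}_j)\le\prod_{i=1}^k(u_i+w).
\end{equation}
\end{lem}
\begin{IEEEproof}
We modify ${\bf W}_j$ so that it is supported on the supersets of $A_j$ and adds up to the identity:
\begin{equation}
{\bf W}^{\uparrow}_j(Y)=\left\{
\begin{array}{ll}
{\bf W}_j(Y),& Y\supsetneq A_j,\\
{\bf I}_w-\sum_{Y'\supsetneq A_j}{\bf W}_j(Y'),& Y=A_j,\\
{\bf 0},&\text{otherwise}.
\end{array}\right.
\end{equation}
If $A_j\subseteq B_j$, then ${\bf W}_j$ already has both properties by (\ref{eq:design}), so ${\bf W}_j^\uparrow={\bf W}_j$.

In $\langle{\bf W}^\uparrow_1,\ldots,{\bf W}^\uparrow_k\rangle$ only sets $Z\supseteq A$ contribute, and all of them have $f(Z)=1$.
Hence, for every pair $(A,B)$,
\begin{equation}
\langle{\bf W}^\uparrow_1,\ldots,{\bf W}^\uparrow_k\rangle=\bigotimes_{j=1}^k\Big(\sum_{Y\subseteq S_j}{\bf W}_j^\uparrow(Y)\Big)={\bf I}_\ell.
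\end{equation}
We now replace ${\bf W}_j^\uparrow$ by ${\bf W}_j$, one block at a time.
The differences are
\begin{equation}
{\bf E}_j=\langle{\bf W}_1,\ldots,{\bf W}_{j-1},\,{\bf W}_j^\uparrow-{\bf W}_j,\,{\bf W}^\uparrow_{j+1},\ldots,{\bf W}^\uparrow_k\rangle.
\end{equation}
They telescope to ${\bf I}_\ell-{\bf H}$, and ${\bf E}_j$ vanishes when $A_j\subseteq B_j$.

For the rank, consider the $(u_i+w)\times w$ matrix
\begin{equation}
\widehat{\bf U}_i=\left[\begin{array}{c}{\bf U}^{(i)}_{B_i}\\ {\bf I}_w\end{array}\right],
\end{equation}
which depends only on $B$.
Each of ${\bf W}_i(Y)$, ${\bf W}_i^\uparrow(Y)$, and their difference can be written as ${\bf L}\widehat{\bf U}_i$, where ${\bf L}$ depends only on $A_i$ and $Y$.
Substituting in (\ref{eq:bracket}) and using the mixed product rule for Kronecker products, we obtain
\begin{equation}
{\bf E}_j(A,B)={\bf L}_A\big(\widehat{\bf U}_1\otimes\cdots\otimes\widehat{\bf U}_k\big).
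\end{equation}
Here ${\bf L}_A$ contains the whole sum over $Z$ and does not depend on $B$.
The inner dimension of this product is $\prod_i(u_i+w)$.
\end{IEEEproof}

\section{Alignment with the Unauthorized Sets}
The second half of the decomposition moves the sum over $Z$ to the side of $B$.
As a result, it involves only the other width of each design.

\begin{lem}\label{lem:down}
We have ${\bf H}=\sum_{j=1}^k{\bf E}'_j$, where the array ${\bf E}'_j$ vanishes whenever $A_j\subseteq B_j$, and
\begin{equation}
\rank({\bf E}'_j)\le\prod_{i=1}^k(v_i+w).
\end{equation}
\end{lem}
\begin{IEEEproof}
Define
\begin{equation}
{\bf W}^{\downarrow}_j(Y)=\left\{
\begin{array}{ll}
{\bf W}_j(Y),& Y\subsetneq B_j,\\
{\bf I}_w-\sum_{Y'\subsetneq B_j}{\bf W}_j(Y'),& Y=B_j,\\
{\bf 0},&\text{otherwise}.
\end{array}\right.
\end{equation}
By (\ref{eq:design}), ${\bf W}^\downarrow_j={\bf W}_j$ when $A_j\subseteq B_j$.
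In $\langle{\bf W}^\downarrow_1,\ldots,{\bf W}^\downarrow_k\rangle$ only sets $Z\subseteq B$ contribute.
All of them have $f(Z)=0$, so this matrix is zero.
Therefore the arrays
\begin{equation}
{\bf E}'_j=\langle{\bf W}^\downarrow_1,\ldots,{\bf W}^\downarrow_{j-1},\,{\bf W}_j-{\bf W}_j^\downarrow,\,{\bf W}_{j+1},\ldots,{\bf W}_k\rangle
\end{equation}
telescope to ${\bf H}$, and ${\bf E}'_j$ vanishes when $A_j\subseteq B_j$.

Let $\widehat{\bf Q}_i=\big[{\bf Q}^{(i)}_{A_i}\;\;{\bf I}_w\big]$, which is a $w\times(v_i+w)$ matrix that depends only on $A$.
Each of ${\bf W}_i(Y)$, ${\bf W}_i^\downarrow(Y)$, and their difference can be written as $\widehat{\bf Q}_i{\bf R}$, where ${\bf R}$ depends only on $B_i$ and $Y$.
Hence
\begin{equation}
{\bf E}'_j(A,B)=\big(\widehat{\bf Q}_1\otimes\cdots\otimes\widehat{\bf Q}_k\big){\bf R}_B,
\end{equation}
with ${\bf R}_B$ independent of $A$.
The inner dimension is $\prod_i(v_i+w)$.
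\end{IEEEproof}

\section{The Share Size}
By Lemma \ref{lem:design}, a block of type I is expensive only in Lemma \ref{lem:down}, and a block of type II is expensive only in Lemma \ref{lem:up}.
It remains to choose the types.
For profiles as in Section V, let
\begin{equation}
a=\sum_ja_j,\qquad b=\sum_jb_j,\qquad t_j=\binom{b_j}{a_j},\qquad t'_j=\binom{|S_j|-a_j}{|S_j|-b_j}.
\end{equation}

\begin{lem}\label{lem:balance}
There is a set $J\subseteq[k]$ such that
\begin{equation}
\prod_{j\in J}t_j\le2^{h(a,b)}\quad\text{and}\quad\prod_{j\notin J}t'_j\le2^{h(a,b)+2r}.
\end{equation}
\end{lem}
\begin{IEEEproof}
The product $\prod_jt_j$ counts those $a$-subsets of a $b$-set that have a prescribed profile.
Thus $\sum_j\log t_j\le\tau$, and similarly $\sum_j\log t'_j\le\tau'$, with $\tau$ and $\tau'$ as in (\ref{eq:h}).
If $\tau=\tau'=0$, any $J$ works.
Otherwise, consider the polytope of points $\theta\in[0,1]^k$ with
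\begin{equation}
\sum_j\theta_j\log t_j\le h(a,b),\qquad\sum_j(1-\theta_j)\log t'_j\le h(a,b).\label{eq:lp}
\end{equation}
It contains the point with all coordinates equal to $\tau'/(\tau+\tau')$, so it has a vertex $\theta$.
At a vertex, $k$ linearly independent constraints are tight, and at most two of them come from (\ref{eq:lp}).
Hence at most two coordinates of $\theta$ are fractional.
Let $J=\{j:\theta_j=1\}$.
The first bound follows from (\ref{eq:lp}).
So does the second, because each fractional coordinate adds at most $\log t'_j\le r$.
\end{IEEEproof}

\begin{lem}\label{lem:golden}
For all $0\le a\le b\le n$, we have $h(a,b)\le\frac n2\log\varphi$.
\end{lem}
\begin{IEEEproof}
Since $\varphi^{-2}+\varphi^{-1}=1$, the binomial theorem gives $\binom ba\varphi^{-2a}\varphi^{-(b-a)}\le1$.
Applying this to both coefficients in (\ref{eq:h}), we get
\begin{equation}
\binom ba\le\varphi^{a+b}\quad\text{and}\quad\binom{n-a}{n-b}\le\varphi^{2n-a-b}.
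\end{equation}
Thus $\tau+\tau'\le2n\log\varphi$.
The claim follows from $\tau\tau'/(\tau+\tau')\le(\tau+\tau')/4$.
\end{IEEEproof}

\begin{IEEEproof}[Proof of Theorem \ref{thm:main}]
Partition $\mathcal A$ and $\mathcal B$ by profile.
This splits $\mathcal A\times\mathcal B$ into at most $(r+1)^{2k}$ nonempty rectangles.
We decompose ${\bf I}_\ell$ on each rectangle separately.

Suppose first that $a_j>b_j$ for some $j$.
Then $A_j\subseteq B_j$ never holds on the rectangle.
We apply Lemma \ref{lem:charge}, with $S=S_j$, to the array that equals ${\bf I}_\ell$ on the rectangle.
This array has rank $\ell$, so each party receives an array of rank at most $2^r\ell$.

Suppose now that $a_j\le b_j$ for all $j$.
Then $a=|A|\le|B|=b$ for the pairs of the rectangle, so $h(a,b)\le h(f)$.
Take $J$ from Lemma \ref{lem:balance}.
Use a design of type I on the blocks in $J$ and a design of type II on the other blocks.
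By Lemma \ref{lem:design},
\begin{equation}
\begin{array}{|c|c|c|}
\hline
\text{block}& u_j+w & v_j+w\\
\hline
j\in J& 3w& \le9t_jw\\
\hline
j\notin J& \le9t'_jw& 3w\\
\hline
\end{array}\nonumber
\end{equation}
Hence both $\prod_j(u_j+w)$ and $\prod_j(v_j+w)$ are at most $9^k\,2^{h(f)+2r}\ell$.
Lemmas \ref{lem:up} and \ref{lem:down} give
\begin{equation}
{\bf I}_\ell=\sum_{j=1}^k({\bf E}_j+{\bf E}'_j)
\end{equation}
on the rectangle, and the $j$th term vanishes whenever $A_j\subseteq B_j$.
We apply Lemma \ref{lem:charge} to that term with $S=S_j$.
Every party lies in one block, so it receives one array, of rank at most
\begin{equation}
2^r\cdot2\cdot9^k\,2^{h(f)+2r}\ell=2^{3r+1}\,9^k\,2^{h(f)}\ell.
\end{equation}
This bound also covers the first case.

Let ${\bf M}_i$ be the sum, over all rectangles, of the arrays received by party $i$.
Then ${\bf M}_i$ belongs to party $i$, equation (\ref{eq:decomp}) holds, and
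\begin{equation}
\rank({\bf M}_i)\le(r+1)^{2k}\,2^{3r+1}\,9^k\,2^{h(f)}\ell.
\end{equation}
Lemma \ref{lem:scheme} now gives (\ref{eq:main}), and Lemma \ref{lem:golden} gives $2^{h(f)}\le\varphi^{n/2}$.
\end{IEEEproof}

\section{Connection to Scalar Linear and Amortized Schemes}
Sections V and VI apply to any designs, including scalar ones.
With $w=1$, take ${\bf U}_B=1$, let ${\bf P}_Z$ be the unit vector indexed by $Z$, and let ${\bf Q}_A={\bf P}_A^T$.
This design has widths $(1,2^{|S|})$.
Using it on half of the blocks, and its transpose on the other half, gives scalar schemes of size $2^{n/2+o(n)}$.
This exponent is due to Nir \cite{Nir}, whose bound is sharper.
The lattice lowers the width from the number of all subsets of a block to the number of $a$-subsets of a single $b$-set, and this accounts for the whole improvement.

Long secrets cannot be avoided by binary linear schemes.
By the counting bound \cite{BGW,Nir}, almost all access structures need a share of $2^{n/2-o(n)}$ bits in any $\F_2$-linear scheme for one bit.
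A scheme for $\lambda$ bits with ratio $\rho$ becomes a scheme for one bit, with shares of at most $\rho\lambda$ bits, when the other secret bits are fixed to zero.
Thus $\rho=O(1.273^n)$ forces $\lambda\ge2^{0.151n-o(n)}$.
The secret length in the first part of Corollary \ref{cor:main} is therefore optimal up to the constant in the exponent.

Two further ingredients have earlier counterparts.
The idea of defeating counting bounds with very long secrets, indexed by Boolean functions, is due to Applebaum {\it et al.} \cite{AARV} and Applebaum and Arkis \cite{AA}.
They used it for conditional disclosure of secrets, and it is close in spirit to the case $a=b$, $m=2$ of Lemma \ref{lem:design}.
An alignment view of that problem appears in \cite{LiSun}.
The idea of working with small blocks and paying for the number of inputs that one coalition can present is due to \cite{ABNP}, where the factors of all blocks are multiplied.
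What is new here is a design that pays this factor in only one of its two widths, so that the blocks of type I and the blocks of type II are paid for separately.

\section{Conclusions}
We showed that every access structure on $n$ parties has a perfect multilinear secret sharing scheme with information ratio $\varphi^{n/2+o(n)}$.
This lowers the best known exponent from $0.496$ to less than $0.3472$.
The construction applies the exact alignment of Hadamard storage codes to the truth table of the access structure.
The optimal exponent remains open, as does the question of whether nonlinear schemes can reach our bound with short secrets.

\section*{Appendix}
{\bf Proof of Lemma \ref{lem:scheme}}:
Let $d_i=\rank({\bf M}_i)$, and factor ${\bf M}_i(A,B)={\bf L}_{A,i}{\bf R}_{B,i}$ with inner dimension $d_i$.
Since ${\bf M}_i$ belongs to party $i$, the factorization stays valid if we set ${\bf L}_{A,i}={\bf 0}$ for $i\notin A$ and ${\bf R}_{B,i}={\bf 0}$ for $i\in B$.
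Consider the linear code
\begin{equation}
\mathcal C=\Big\{({\bf s},{\bf y}_1,\ldots,{\bf y}_n):\;\sum_{i=1}^n{\bf L}_{A,i}{\bf y}_i={\bf s}\;\text{ for all }A\in\mathcal A\Big\}.
\end{equation}
By (\ref{eq:decomp}), for every $B\in\mathcal B$ and every ${\bf s}$, the vector
\begin{equation}
{\bf c}_B({\bf s})=({\bf s},\,{\bf R}_{B,1}{\bf s},\ldots,{\bf R}_{B,n}{\bf s})
\end{equation}
lies in $\mathcal C$.
Its components at the parties of $B$ are zero.

Fix $B_0\in\mathcal B$, which exists because $f(\emptyset)=0$.
To share ${\bf s}$, the dealer adds to ${\bf c}_{B_0}({\bf s})$ a uniformly random codeword with first component zero, and gives ${\bf y}_i$ to party $i$.
The encoding is linear, and its output is uniform among the codewords with first component ${\bf s}$.

A set $A\in\mathcal A$ recovers ${\bf s}=\sum_{i\in A}{\bf L}_{A,i}{\bf y}_i$.
For a set $B\in\mathcal B$ and two secrets ${\bf s}$ and ${\bf s}'$, adding ${\bf c}_B({\bf s}'-{\bf s})$ is a bijection from the encodings of ${\bf s}$ to the encodings of ${\bf s}'$.
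It leaves the shares of $B$ unchanged, so these shares have the same distribution under both secrets.
\hfill$\Box$

\end{document}
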